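\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}\newcommand{\cE}{\mathcal E}
\newcommand{\reg}{\mathrm{reg}}\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\Sing}{Sing}
\title{Local fundamental groups on projective symplectic varieties}
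\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We show that the local fundamental group of an isolated singular point of a
projective symplectic variety has order bounded in terms of the dimension.
In dimension $2n$ at most $16^n$ of these groups are nontrivial, and this number
is sharp. The singularities need not be quotient singularities.
\end{abstract}
\tableofcontents

\section{Introduction}
Compact hyperK\"ahler manifolds are expected to form finitely many deformation
types in each dimension \cite[Conjecture 1]{BeaList}. For singular symplectic
varieties in the sense of \cite{Bea}, the corresponding finiteness would have a
local consequence: only boundedly many singular points, with bounded local
fundamental groups, could appear. It is an open problem to prove such bounds.

For surfaces they are classical; for instance, a K3 surface has at most $16$
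nodes \cite{Nik}. Fu-Menet \cite{FM}, extending the work of Guan \cite{Guan},
treated primitive symplectic fourfolds with isolated \emph{quotient}
singularities. They showed that there are at most $91$ singular points and bounded
the local groups. In any dimension, primitive symplectic varieties with a
Lagrangian fibration form finitely many locally trivial deformation types
\cite{EFGMS}.

Many isolated symplectic singularities, however, are not quotient singularities,
and there are infinitely many even with simply connected link \cite{BBFJLS}.
The orbifold argument uses the Riemann-Roch correction terms
$1/\det(1-\gamma)$, which are visibly positive. On a singular germ the
corresponding terms are values of rational functions with no evident sign, and the
remaining part of $\chi(\OO_X)$ has no evident sign either. In this paper we
determine both signs. As a result we bound the local fundamental groups of
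arbitrary isolated singular points in every dimension
(Theorem \ref{thm:main}), with no assumption on fibrations, on Betti numbers, or
on the other singularities of the variety.

\subsection*{Conventions and setup}
We work over $\C$ and fix $n\ge2$. A symplectic variety is a normal variety whose
regular locus has a closed nondegenerate $2$-form $\sigma$ that extends to a
resolution. Its singularities are canonical, hence rational.

Let $x\in X$ be an isolated singular point of a symplectic variety of dimension
$2n$. By a theorem of Odaka \cite[Corollary 1.3]{Od}, which builds on
\cite{NO,XZ}, the analytic germ $(X,x)$ is that of a conical symplectic variety
$Y$ at its vertex $o$, and $Y\setminus o$ is a hyperK\"ahler cone. We write $r$ for
the radius, $I,J,K$ for the complex structures, and
\[
 \xi_0=r\partial_r,\qquad \xi_1=I\xi_0,\qquad\xi_2=J\xi_0,\qquad\xi_3=K\xi_0 .
\]
The link is a compact manifold, so $\xi_1,\xi_2,\xi_3$ integrate to an action of
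$\mathrm{Sp}(1)$. Thus $\xi_0,\xi_1$ generate a good $\C^*$-action, for which the
parallel symplectic form has weight $2$ (cf.\ \cite[Proposition 2.1]{LL}).

The \emph{local fundamental group} $\Gamma=\Gamma_x:=\pi_1(Y\setminus o)$ is
finite, as the link has positive Ricci curvature. The universal cover of
$Y\setminus o$ is $C\setminus o$ for a normal affine cone
\[
 C=\Spec R,\qquad R=\textstyle\bigoplus_{k\ge0}R_k,\qquad Y=C/\Gamma .
\]
Here $R_k$ is the space of holomorphic functions on $C\setminus o$ with
$\xi_0f=kf$. The structures above lift to $C\setminus o$, and $\Gamma$ acts freely
and preserves them. For $\gamma\in\Gamma$ and $0<t<1$, put
\begin{equation}\label{eq:HF}
 H_\gamma(t)=\sum_{k\ge0}\tr(\gamma|R_k)\,t^k,\qquad
 u=t+t^{-1}-2\in(0,\infty),\qquad F_\gamma(u)=t^nH_\gamma(t).
\end{equation}
If $C=\C^{2n}$ and $\gamma$ has eigenvalues $e^{\pm i\alpha_j}$, then
$F_\gamma(u)=\prod_j(u+2-2\cos\alpha_j)^{-1}$. Our first theorem says that the
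qualitative behaviour of this product persists on every $C$.

\begin{theorem}[Monotonicity]\label{thm:mono}
For every $\gamma\in\Gamma$, the function $F_\gamma$ is real, positive and
non-increasing, and $u^nF_\gamma(u)$ is non-decreasing. In particular
$0<F_\gamma(u)\le u^{-n}$.
\end{theorem}

For $\gamma\ne1$ the rational function $H_\gamma$ is regular at $t=1$
(Lemma \ref{lem:koszul}). We define
\[
 \rho(x):=\frac1{|\Gamma_x|}\sum_{\gamma\in\Gamma_x\setminus\{1\}}H_\gamma(1).
\]
We can now state the main result.

\begin{theorem}[Boundedness of local fundamental groups]\label{thm:main}
Let $X$ be a projective symplectic variety of dimension $2n$, and let $x$ run over
its isolated singular points.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have
\[
 4^{-n}\sum_x\Bigl(1-\frac1{|\Gamma_x|}\Bigr)\ \le\ \sum_x\rho(x)\ \le\
 \chi(X,\OO_X)\ \le\ 2^{2n-1}.
\]
In particular $\Gamma_x\ne1$ for at most $2^{2n+1}\chi(X,\OO_X)\le16^n$ points $x$.
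\item There is an integer $N(n)$, depending only on $n$, with $|\Gamma_x|\le N(n)$
for all $x$.
\end{enumerate}
\end{theorem}

All inequalities in (i) are equalities for $A/\{\pm1\}$, where $A$ is an abelian
variety of dimension $2n$.

\begin{corollary}[Boundedness of Cartier indices]\label{cor:index}
Let $X$ be a projective symplectic variety of dimension $2n$ with isolated
singularities, for example any terminal projective symplectic fourfold.
Then $N(n)!\,D$ is Cartier for every $\Q$-Cartier Weil divisor $D$ on $X$.
\end{corollary}

These results do not settle the whole boundedness problem for singularities. They
give no bound on the number of singular points with simply connected link, nor on
the local fundamental groups at non-isolated points.

\subsection{The main ingredients}
The proof has three parts.
\begin{enumerate}
\item A positivity property of heat kernels. On a Ricci-flat K\"ahler manifold,
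the Dolbeault heat supertrace is an average of $\det(1-h)$ over the holonomies $h$
of Brownian loops. For symplectic holonomy this determinant is nonnegative. The
property holds for all times and needs no completeness, so it survives near
singularities. For other positivity results on hyperK\"ahler manifolds, concerning
the Riemann-Roch polynomial and the Segre forms, see \cite{Jiang,FWWZ}.
\item Lower bounds for $\rho(x)$. The numbers $H_\gamma(1)$ are totally positive
and have small denominators, which gives the first inequality in (i). Together with
Birkar's non-vanishing theorem \cite{Bir}, monotonicity shows that $\rho(x)$ tends
to infinity with $|\Gamma_x|$.
\item An index computation for the singular Ricci-flat metric of $X$. It identifies
the contribution of the non-contractible loops near $x$ with $\rho(x)$. We never
compare this metric with the cone metric.
\end{enumerate}

\subsection{Plan of the proof}
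In \S\ref{sec:cone} we establish the positivity property and apply it on the link
to prove Theorem \ref{thm:mono}. In \S\ref{sec:rho} we estimate $\rho(x)$. Both
sections are local. The global argument is in \S\ref{sec:index}, where the
positivity property is applied again, this time on $X^{\reg}$. The pieces are
assembled in \S\ref{sec:end}.

\section{Analysis on the hyperK\"ahler cone}\label{sec:cone}

\subsection{Heat kernels and symplectic holonomy}
Let $W$ be a Riemannian manifold, possibly incomplete. Let $E$ be a Hermitian
bundle of rank $2n$ on $W$, with a unitary connection and a parallel nondegenerate
alternating form. Denote by $\Delta_q$ the Friedrichs extension of
$\nabla^*\nabla$ on $\bigwedge^qE$, and by
$K^q_\tau(p',p):\bigwedge^qE_p\to\bigwedge^qE_{p'}$ the smooth kernel of
$e^{-\tau\Delta_q}$. Let $\gamma$ be an isometry of $W$, lifted to $E$ so as to
preserve all these structures.

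\begin{lemma}[Positivity]\label{lem:pos}
We have $|K^q_\tau|\le K^0_\tau$ in operator norm. For every $p\in W$ and $\tau>0$,
\begin{equation}\label{eq:density}
 \sum_{q=0}^{2n}(-1)^qy^{q-n}\tr\bigl(\gamma K_\tau^q(\gamma^{-1}p,p)\bigr)
\end{equation}
is a polynomial in $w=y+y^{-1}-2$, of degree at most $n$, with nonnegative real
coefficients.
\end{lemma}
\begin{proof}
Fix $p,p'$. Let $\mathcal C$ be the convex cone generated by the maps
$\bigwedge^\bullet h$, where $h:E_p\to E_{p'}$ is unitary and symplectic. These maps
form a compact set and have component $1$ in degree zero, so $\mathcal C$ is closed.

The covariant Feynman-Kac formula for the Friedrichs extension \cite{DT} reads
\[
 (e^{-\tau\Delta_\bullet}s)(p')=\mathbb E\bigl[\mathbf 1_{\{\tau<T\}}\,
 \textstyle(\bigwedge^\bullet P_\tau^{-1})\,s(B_\tau)\bigr].
\]
Here $B$ is Brownian motion from $p'$, generated by the Laplacian, $T$ is its
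lifetime, and $P_\tau$ is stochastic parallel transport in $E$, which is unitary
and symplectic. Trivialize $E$ near $p$ by parallel transport along radial
geodesics. The formula shows that $\int K^\bullet_\tau(p',z)\phi(z)\,dz\in\mathcal C$
for each smooth $\phi\ge0$ supported near $p$. Letting $\phi$ tend to the Dirac mass
gives
\[
 K^\bullet_\tau(p',p)=\textstyle\sum_ia_i\bigwedge^\bullet h_i,\qquad a_i\ge0,\qquad
 \sum_ia_i=K^0_\tau(p',p).
\]
The first assertion follows. For $p'=\gamma^{-1}p$, the expression
\eqref{eq:density} becomes $\sum_ia_iy^{-n}\det(1-y\gamma h_i)$. A unitary
symplectic automorphism $h$ has eigenvalues
$e^{\pm i\alpha_1},\dots,e^{\pm i\alpha_n}$, so that
\[
 y^{-n}\det(1-yh)=\prod_{j=1}^n(w+2-2\cos\alpha_j).\qedhere
\]
\end{proof}

\subsection{Homogeneous harmonic forms}
In the rest of this section, $E$ is the bundle of $(0,1)$-forms on $C\setminus o$
and $S=\{r=1\}$. We use the following standard facts. Since the metric is
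Ricci-flat and K\"ahler,
\begin{equation}\label{eq:weitz}
 \nabla^*\nabla=2(\db\db^*+\db^*\db)=2(\nabla^{0,1})^*\nabla^{0,1}
 \qquad\text{on }\textstyle\bigwedge^qE .
\end{equation}
We have $\nabla\xi_0=\mathrm{id}$, and the curvature is annihilated by contraction
with each of $\xi_0,\dots,\xi_3$. Hence radial parallel transport identifies $E$,
with its connection, with the pullback of $E|_S$. Writing $\Delta_q$ for the
connection Laplacian on $S$, we get
\begin{equation}\label{eq:radial}
 \nabla^*\nabla(r^\mu a)=r^{\mu-2}\bigl(\Delta_q-\mu(\mu+4n-2)\bigr)a
\end{equation}
for sections $a$ of $\bigwedge^qE|_S$. The fields $\xi_1,\xi_2,\xi_3$ are Killing.
By the curvature property, the operators $\nabla_{\xi_j}$, $j=1,2,3$, commute with
$\Delta_q$. They are skew-adjoint, commute with $\Gamma$, and satisfy
\begin{equation}\label{eq:sp1}
 [\nabla_{\xi_2},\nabla_{\xi_3}]=-2\nabla_{\xi_1}.
\end{equation}

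We say that a form $\alpha$ has \emph{degree} $\mu$ if
$\nabla_{\xi_0}\alpha=\mu\alpha$, and \emph{charge} $\kappa$ if
$\nabla_{\xi_1}\alpha=i\kappa\alpha$. For real $\mu\ge0$, let $\cH^q_\mu$ be the
space of harmonic $(0,q)$-forms of degree $\mu$. By \eqref{eq:radial} it is the
eigenspace of $\Delta_q$ for $\mu(\mu+4n-2)$. Put
\[
 \cA^q_\mu:=\bigoplus_{0\le j\le\mu/2}r^{2j}\cH^q_{\mu-2j}
 =\bigoplus_\kappa\cA^q_{\mu,\kappa},
\]
where the second decomposition is by charge. Let $\iota$ be contraction with the
$(0,1)$-field $\frac12(\xi_0+i\xi_1)$.

\begin{lemma}\label{lem:complex}
The operators $\db$ and $\iota$ induce maps
$\cA^q_{\mu,\kappa}\to\cA^{q+1}_{\mu-1,\kappa+1}$ and
$\cA^q_{\mu,\kappa}\to\cA^{q-1}_{\mu+1,\kappa-1}$ respectively. If
$\cA^q_{\mu,\kappa}\ne0$, then $\kappa\le\mu$.
\end{lemma}
\begin{proof}
On $(0,q)$-forms, the Lie derivatives along $\xi_0$ and $\xi_1$ are
$\nabla_{\xi_0}+q$ and $\nabla_{\xi_1}-iq$. They commute with $\db$ and $\iota$,
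which gives the shifts of degree and charge.

Let $\alpha\in\cH^q_\mu$. The forms $\db\alpha$ and $\db^*\alpha$ are harmonic of
degree $\mu-1$. They vanish if $\mu<1$, by \eqref{eq:radial} and $\Delta_q\ge0$.
Since $\nabla\xi_0=\mathrm{id}$, the forms $\nabla^*\nabla(\iota\alpha)$ and
$\nabla^*\nabla(\db r^2\wedge\alpha)$ are constant multiples of $\db^*\alpha$ and
$\db\alpha$. For $\beta$ harmonic of degree $\mu-1\ge0$ we have
$\nabla^*\nabla(r^2\beta)=-(8n+4\mu-4)\beta$. Thus $\iota\alpha$ and
$\db r^2\wedge\alpha$ become harmonic after subtracting multiples of
$r^2\db^*\alpha$ and $r^2\db\alpha$, so they belong to $\cA_{\mu+1}^\bullet$. The
first assertion follows by the Leibniz rule.

For the second it suffices to consider $0\ne r^\mu a\in\cH^q_\mu$ of charge
$\kappa\ge0$. The section $s=r^\kappa a$ satisfies $\nabla_{\xi_0+i\xi_1}s=0$, so
$\nabla^{0,1}s$ has no radial component. We may therefore integrate by parts over
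$\{1\le r\le2\}$ without boundary terms, and \eqref{eq:weitz} gives
$\int\langle\nabla^*\nabla s,s\rangle=2\int|\nabla^{0,1}s|^2\ge0$. By
\eqref{eq:radial} this says $\mu(\mu+4n-2)\ge\kappa(\kappa+4n-2)$, that is,
$\mu\ge\kappa$.
\end{proof}

\subsection{Monotonicity of the characters}
The character identity below is of the kind used for the superconformal index of
hyperK\"ahler cones \cite{BGD}. We need the identity and also its first derivative.

\begin{proof}[Proof of Theorem \ref{thm:mono}]
For $0<t<1$ and real $\theta$, put
\[
 Z_q(t,\theta)=\sum_{\mu,\kappa}t^\mu e^{i\kappa\theta}
 \tr(\gamma|\cA^q_{\mu,\kappa}),\qquad
 P(t,y)=t^{2n}\sum_q(-1)^qy^{q-n}Z_q(t,0).
\]
By Weyl's law, $Z_q$ and its $\theta$-derivatives converge absolutely.

\emph{Step 1: two identities.}
From $\nabla\xi_0=\mathrm{id}$ we obtain
\[
 \db\iota+\iota\db=\tfrac12\nabla_{\xi_0+i\xi_1}+q=\tfrac12(\mu-\kappa)+q
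 \qquad\text{on }\cA^q_{\mu,\kappa}.
\]
The complex $(\cA^\bullet,\db)$ is the direct sum of the finite-dimensional
subcomplexes on which $\mu+q$ and $\kappa-q$ are fixed. The scalar above is
constant on each of them, and the subcomplex is exact unless it vanishes. By
Lemma \ref{lem:complex} it vanishes only if $q=0$ and $\kappa=\mu$. Such a
subcomplex is concentrated in $q=0$, so it consists precisely of the holomorphic
functions of degree $\mu$. Hence
\begin{equation}\label{eq:char}
 \sum_q(-1)^q(te^{-i\theta})^qZ_q(t,\theta)=H_\gamma(te^{i\theta}).
\end{equation}
By \eqref{eq:sp1}, the operator $\gamma\nabla_{\xi_1}$ is a commutator on
$\cA^q_\mu$. Thus it has trace zero, and $\partial_\theta Z_q(t,0)=0$. Multiplying
\eqref{eq:char} by $(te^{i\theta})^n$ now gives
\[
 P(t,te^{-i\theta})=(te^{i\theta})^nH_\gamma(te^{i\theta})+O(\theta^2).
\]
Comparing the terms of order zero and one in $\theta$, we find
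\begin{equation}\label{eq:two}
 P(t,t)=t^nH_\gamma(t),\qquad
 (\partial_yP)(t,t)=-\frac d{dt}\bigl(t^nH_\gamma(t)\bigr).
\end{equation}

\emph{Step 2: positivity of $P$.}
We have $(1-t^2)Z_q(t,0)=\sum_\mu t^\mu\tr(\gamma|\cH^q_\mu)$. Put $s=-\log t$. If
$\lambda=\mu(\mu+4n-2)$, then
\[
 t^{\mu+2n-1}=e^{-s\sqrt{\lambda+(2n-1)^2}}
 =\int_0^\infty\frac{s\,e^{-s^2/4\tau}}{2\sqrt\pi\,\tau^{3/2}}\,
 e^{-(2n-1)^2\tau}e^{-\tau\lambda}\,d\tau .
\]
So $Z_q(t,0)$ is the integral of $\Tr(\gamma e^{-\tau\Delta_q})$ against a positive
measure in $\tau$ which does not depend on $q$. Lemma \ref{lem:pos}, applied to
$W=S$ and integrated over $S$, gives
\[
 P(t,y)=\sum_{j=0}^np_j(t)\,(y+y^{-1}-2)^j,\qquad p_j(t)\ge0 .
\]

\emph{Step 3: conclusion.}
In the variable $u$, the identities \eqref{eq:two} read
\[
 F_\gamma(u)=\sum_{j=0}^np_j(t)u^j,\qquad
 -uF_\gamma'(u)=\sum_{j=0}^nj\,p_j(t)u^j .
\]
Therefore $0\le-uF_\gamma'\le nF_\gamma$, which is the asserted monotonicity.
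Finally $u^nF_\gamma(u)=(1-t)^{2n}H_\gamma(t)$ tends to $1$ as $u\to\infty$. This
gives $F_\gamma\le u^{-n}$. It also shows that $F_\gamma$ is positive for large
$u$, hence for all $u$.
\end{proof}

\begin{remark}
Let $C$ be the closure of the minimal nilpotent orbit of $\mathfrak{sl}_3$, and let
$\gamma$ be conjugation by $\operatorname{diag}(1,\zeta,\zeta^2)$ with
$\zeta=e^{2\pi i/3}$. The Weyl character formula gives
$H_\gamma=(1+t^2+t^4)^{-1}$. Thus $F_\gamma=(u+1)^{-1}(u+3)^{-1}$ and
$H_\gamma(1)=1/3$.
\end{remark}

\section{Lower bounds for the local term}\label{sec:rho}

\subsection{Koszul complexes and integrality}\label{sec:koszul}
Let $\gamma\in\Gamma$ have order $m>1$, and let $\zeta$ be a primitive $m$-th root
of unity. Since $\langle\gamma\rangle$ acts freely on $C\setminus o$, the functions
$f\in R$ with $\gamma f=\zeta f$ have $o$ as their only common zero. Choose
linearly independent homogeneous ones $f_1,\dots,f_\ell$ with the same property,
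and let $\mathsf K$ be their Koszul complex over $R$. It is
$\gamma$-equivariant and has finite-dimensional homology. We write $\chi_\gamma$
for the alternating sum of the traces of $\gamma$ on homology or cohomology.

\begin{lemma}\label{lem:koszul}
The series $H_\gamma$ is a rational function over $\Q(\zeta)$, regular at $t=1$, and
\[
 \chi_\gamma(\mathsf K)=(1-\zeta)^\ell H_\gamma(1),\qquad
 (1-\zeta)^{2n}H_\gamma(1)\in\Z[\zeta].
\]
\end{lemma}
\begin{proof}
The graded character of $\mathsf K$ is
$H_\gamma(t)\prod_i(1-\zeta t^{\deg f_i})$. It is also the graded character of the
homology, hence a polynomial. This proves everything but the last assertion.

Replace the $f_i$ by a general basis of their span, and localize at $o$. This does
not change the homology. The first $2n$ elements are now a system of parameters, so
their Koszul complex $\mathsf K'$ has finite-dimensional homology. Each further
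element multiplies $\chi_\gamma$ by $1-\zeta$. Thus
$(1-\zeta)^{2n}H_\gamma(1)=\chi_\gamma(\mathsf K')\in\Z[\zeta]$.
\end{proof}

The number $H_\gamma(1)$ is the local Lefschetz number of Baum-Fulton-Quart
\cite{BFQ}. By Theorem \ref{thm:mono},
\begin{equation}\label{eq:H1}
 H_\gamma(1)=\lim_{u'\to0}F_\gamma(u')\ge F_\gamma(u)>0\qquad(\gamma\ne1,\ u>0).
\end{equation}

\begin{proposition}\label{prop:uniform}
We have $\rho(x)\ge4^{-n}(1-1/|\Gamma|)$.
\end{proposition}
\begin{proof}
Let $\gamma$ have order $m>1$, and let $a$ run over $(\Z/m)^\times$. The Galois
automorphism $\zeta\mapsto\zeta^a$ sends $H_\gamma(1)$ to $H_{\gamma^a}(1)$. By
Lemma \ref{lem:koszul} and \eqref{eq:H1}, the norm
$\prod_a(1-\zeta^a)^{2n}H_{\gamma^a}(1)$ is a nonzero integer. Since
$|1-\zeta^a|\le2$, the positive numbers $H_{\gamma^a}(1)$ have geometric mean, hence
arithmetic mean, at least $4^{-n}$. The sets $\{\gamma^a\}_a$ partition
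$\Gamma\setminus\{1\}$, and summing over them gives the result.
\end{proof}

\subsection{Growth with the order of the group}
We use Birkar's theorem \cite[Theorem 1.1]{Bir}: for each $d$ there is an integer
$b>0$ such that $H^0(Z,-bK_Z)\ne0$ for every klt Fano variety $Z$ of dimension $d$.
Take $d=2n-1$ and put $k_n=2nb$.

\begin{proposition}\label{prop:growth}
For $0<t<1$ and $u=t+t^{-1}-2$,
\[
 \rho(x)\ge\frac{t^n}{1-t^{k_n}}-\frac1{u^n|\Gamma|}.
\]
\end{proposition}
\begin{proof}
Suppose that $\lambda\in\C^*$ acts nontrivially on $Y$. Its fixed locus in
$Y\setminus o$ is isotropic if $\lambda^2\ne1$ and symplectic if $\lambda=-1$. As
$n\ge2$, it has codimension at least two in both cases. So
$Y\setminus o\to Z:=\Proj R^\Gamma$ is a principal bundle, under the effective
quotient of $\C^*$, outside codimension two. The canonical bundle of $Y\setminus o$
has a nowhere vanishing section of weight $2n$. It follows that
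$H^0(Z,-jK_Z)=R^\Gamma_{2nj}$ for $j\ge0$, and that $-K_Z$ is ample. Moreover $Z$
has quotient singularities.

Birkar's theorem gives a nonzero element of $R^\Gamma_{k_n}$. Its powers show that
\[
 \frac1{|\Gamma|}\sum_{\gamma\in\Gamma}F_\gamma(u)
 =t^n\sum_k\dim R^\Gamma_k\,t^k\ge\frac{t^n}{1-t^{k_n}} .
\]
Now use \eqref{eq:H1} for $\gamma\neq1$, and $F_1(u)\le u^{-n}$.
\end{proof}

\section{The index of the Dolbeault operator on
\texorpdfstring{$X$}{X}}\label{sec:index}
In this section $X$ is a projective symplectic variety of dimension $2n$. We prove
the following.

\begin{theorem}[Riemann-Roch inequality]\label{thm:RR}
We have $\sum_x\rho(x)\le\chi(X,\OO_X)\le2^{2n-1}$, where $x$ runs over the isolated
singular points.
\end{theorem}

\subsection{The singular Ricci-flat metric}\label{sec:metric}
Fix an ample line bundle on $X$. Its first Chern class contains a Ricci-flat
K\"ahler metric $g$ on $X^{\reg}$ with the following properties.
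\begin{enumerate}[label=\textup{(M\arabic*)}]
\item\label{M1} Near every point of $X$ it has a bounded potential \cite{EGZ}.
\item\label{M2} Every holomorphic form on $X^{\reg}$ is parallel
\cite[Theorem A]{GGK}.
\item\label{M3} Its metric completion is a non-collapsed $\mathrm{RCD}(0,4n)$ space
homeomorphic to $X$ \cite[Corollary 1.2]{GSS}.
\item\label{M4} In this completion, $\Sing X$ has Hausdorff dimension at most
$4n-4$. This is deduced from the RCD property in \cite[\S4]{Sz}. It is immediate
from \ref{M3} if $\Sing X$ is finite.
\end{enumerate}
From the RCD property we use two standard consequences. Balls of radius $s$ have
volume $O(s^{4n})$, and the scalar heat kernel is $O(\tau^{-2n})$ for $\tau\le1$.
By \ref{M2}, Lemma \ref{lem:pos} applies to the bundle of $(0,1)$-forms on
$X^{\reg}$, on its open subsets, and on their coverings.

Let $2\le p<4$. By \ref{M4} we can cover $\Sing X$ by finitely many balls
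$B(z_i,s_i)$, centred on it, with $\sum_is_i^{4n-p}$ arbitrarily small. Take
$s_i^{-1}$-Lipschitz functions with values in $[0,1]$, equal to $0$ on $B(z_i,s_i)$
and to $1$ outside $B(z_i,2s_i)$, and form their minimum. By the volume bound we
obtain compactly supported Lipschitz functions $\eta_j$ on $X^{\reg}$ with
\begin{equation}\label{eq:cutoff}
 0\le\eta_j\le1,\qquad\eta_j\to1\text{ pointwise},\qquad
 \|\nabla\eta_j\|_{L^p}\to0 .
\end{equation}

\subsection{Self-adjointness and locality}
The next lemma combines a refined Kato inequality (cf.\ \cite{CGH}) with the usual
proof of the $L^p$ Liouville theorem.

\begin{lemma}\label{lem:esa}
Let $W$ be a connected Riemannian $4n$-manifold of finite volume which has cutoffs
\eqref{eq:cutoff} for each $2\le p<4$. Let $D$ be a symmetric operator of Dirac
type, with Clifford multiplication $c$. Suppose that
\[
 D=c\circ\nabla+A,\qquad D^2=\nabla^*\nabla+V
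\]
for a unitary connection $\nabla$ and bounded endomorphisms $A,V$. Then $D$ is
essentially self-adjoint on $C_c^\infty$, and the square of its closure is the
Friedrichs extension of $D^2$.
\end{lemma}
\begin{proof}
The second assertion follows from the first. For the first it suffices to show, for
one $\lambda>0$, that every $\psi\in L^2$ with $D\psi=\pm i\lambda\psi$ vanishes.
Such a $\psi$ is smooth. Put $h=1+|\psi|^2$ and $L=\operatorname{div}\nabla$. For
large $\lambda$,
\[
 |c\circ\nabla\psi|\le2\lambda|\psi|,\qquad
 \tfrac12Lh\ge|\nabla\psi|^2+\tfrac12\lambda^2|\psi|^2 .
\]
At a given point, choose a unit vector $e$ with $\nabla h=|\nabla h|e$, and write
$|\nabla\psi|^2=|\nabla_e\psi|^2+\beta^2$ with $\beta\ge0$. Then
$|\nabla h|^2\le4h|\nabla_e\psi|^2$. The first inequality above gives
$|\nabla_e\psi|\le2\lambda|\psi|+\sqrt{4n}\,\beta$, so by Cauchy-Schwarz
\[
 \varepsilon|\nabla_e\psi|^2\le\tfrac14\lambda^2|\psi|^2+\beta^2,\qquad
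 \varepsilon:=(4n+16)^{-1}.
\]
Therefore $v=h^{(1-\varepsilon)/2}$ satisfies
\begin{equation}\label{eq:subh}
 Lv\ge(1-\varepsilon)\frac vh\Bigl(|\nabla\psi|^2+\tfrac12\lambda^2|\psi|^2
 -(1+\varepsilon)|\nabla_e\psi|^2\Bigr)
 \ge(1-\varepsilon)\frac{v}{4h}\lambda^2|\psi|^2 .
\end{equation}
Since $v\in L^{2/(1-\varepsilon)}$, there are $\delta>0$ and $s>2$ with
$v^{1+\delta}\in L^s$. Take the cutoffs for $p=2s/(s-1)<4$. Testing $Lv\ge0$ against
$\eta_j^2v^\delta$ gives
\[
 \int\eta_j^2v^{\delta-1}|\nabla v|^2\le\frac4{\delta^2}\int v^{1+\delta}|\nabla\eta_j|^2
 \le\frac4{\delta^2}\|v^{1+\delta}\|_{L^s}\|\nabla\eta_j\|_{L^p}^2\longrightarrow0 .
\]
So $v$ is constant, and \eqref{eq:subh} forces $\psi=0$.
\end{proof}

Apply this to $D=\sqrt2(\db+\db^*)$ on the $(0,\bullet)$-forms of $X^{\reg}$, where
$D^2=\nabla^*\nabla$. Denote the Friedrichs extension by $\Delta_X$. By
Lemma \ref{lem:pos} and the scalar bound, $\Tr e^{-\tau\Delta_X}=O(\tau^{-2n})$. The
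kernel of $\Delta_X$ consists of the parallel forms. By \ref{M2}, its part of degree
$q$ is conjugate to $H^0(X^{\reg},\Omega^q)$. This space has dimension
$h^q(X,\OO_X)$, by the extension theorem \cite[Theorem 1.4]{GKKP}, Hodge symmetry on
a resolution, and rationality of the singularities. Parallel forms are determined
by their values at one point, so $h^q(X,\OO_X)\le\binom{2n}q$. The McKean-Singer
formula now gives, for every $\tau>0$,
\begin{equation}\label{eq:MS}
 \Str e^{-\tau\Delta_X}=\chi(X,\OO_X)\le\sum_{q\text{ even}}\binom{2n}q=2^{2n-1}.
\end{equation}

To localize such traces we use finite propagation speed, as in \cite{CGT}.

\begin{lemma}\label{lem:local}
Let $\Delta,\Delta'\ge0$ be Friedrichs extensions of operators
$\nabla^*\nabla+V$, with $V$ bounded, on two Riemannian manifolds. Assume that they
commute with isometric actions of $\gamma$, and that some negative power of
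$1+\Delta$ and of $1+\Delta'$ is of trace class. Let $\phi$ be the characteristic
function of a $\gamma$-invariant measurable set $Q$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If the two sets of data are equivariantly identified over the
$\delta$-neighbourhood of $Q$ for some $\delta>0$, then
$\Tr(\phi\gamma e^{-\tau\Delta})-\Tr(\phi\gamma e^{-\tau\Delta'})\to0$ as $\tau\to0$.
\item If $\gamma$ moves every point of $Q$ by at least some $\delta>0$, then
$\Tr(\phi\gamma e^{-\tau\Delta})\to0$ as $\tau\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $e^{-\tau\Delta}=(4\pi\tau)^{-1/2}\int e^{-s^2/4\tau}\cos(s\sqrt\Delta)\,ds$.
Split the integral by an even smooth cutoff which is supported in $|s|<\delta/2$ and
equals $1$ near $0$. The outer part is $f_\tau(\Delta)$, where
$|f_\tau(\lambda)|\le C_k\tau(1+\lambda)^{-k}$ for all $k$ and $\tau\le1$. So its
trace norm tends to zero. By the energy estimate, $\cos(s\sqrt\Delta)$ has
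propagation speed one. In case (a), the inner parts for $\Delta$ and $\Delta'$
therefore agree on sections supported in $Q$. In case (b), the kernel of the inner
part vanishes at $(\gamma^{-1}p,p)$ for $p\in Q$.
\end{proof}

\subsection{The contribution of an isolated singular point}\label{sec:contribution}
Fix an isolated singular point $x$ and identify $(X,x)$ with $(Y,o)$. For a small
$r_0>0$, put
\[
 \Omega=\{0<r<2r_0\}\supset Q=\{0<r<r_0\},
\]
and let $\widetilde\Omega\supset\widetilde Q$ be their preimages in $C$. From now on
these sets carry the metric $g$ and its lift, not the cone metric. Let
$\Delta_\Omega$ and $\Delta_{\widetilde\Omega}$ be the Friedrichs Laplacians on
$(0,\bullet)$-forms.

The heat kernel of $\Omega$ is the sum of the $\Gamma$-translates of that of
$\widetilde\Omega$. Hence the scalar heat kernels of both are bounded by that of
$X^{\reg}$, and both operators satisfy the trace class hypothesis of
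Lemma \ref{lem:local}. Moreover,
\begin{equation}\label{eq:images}
 \Str(\mathbf 1_Qe^{-\tau\Delta_\Omega})
 =\frac1{|\Gamma|}\sum_{\gamma\in\Gamma}c_\gamma(\tau),\qquad
 c_\gamma(\tau):=\Str(\mathbf 1_{\widetilde Q}\,\gamma\,
 e^{-\tau\Delta_{\widetilde\Omega}}).
\end{equation}

\begin{proposition}\label{prop:lefschetz}
For $\gamma\ne1$ we have $c_\gamma(\tau)\to H_\gamma(1)$ as $\tau\to0$.
\end{proposition}
\begin{proof}
We place the germ in a compact space and compute the index of the Koszul complex
$\mathsf K$ of \S\ref{sec:koszul} in two ways.

\emph{Step 1: a compact model.}
Choose a $\gamma$-equivariant projective compactification $M$ of $C$ which is
smooth away from $o$. As $\mathsf K$ is exact on $C\setminus o$, it extends to an
equivariant perfect complex on $M$ supported at $o$. There is an equivariant ample
line bundle on $M$, so this complex is represented by a bounded complex of
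equivariant vector bundles. Let $\cE^+$ and $\cE^-$ be the sums of its even and odd
terms. Taking cohomology, and taking the derived fibre at $o$, we get
\begin{equation}\label{eq:Epm}
 \chi_\gamma(M,\cE^+)-\chi_\gamma(M,\cE^-)=\chi_\gamma(\mathsf K),\qquad
 \tr(\gamma|\cE^+_o)-\tr(\gamma|\cE^-_o)=(1-\zeta)^\ell .
\end{equation}
Exactness gives a smooth equivariant isomorphism $\Phi:\cE^+\to\cE^-$ over
$M\setminus o$.

Give $M\setminus o$ an invariant Hermitian metric which equals $g$ on
$\widetilde\Omega$. Near $o$, trivialize $\cE^\pm$ holomorphically and equivariantly
as $\OO\otimes\cE_o^\pm$. Choose invariant metrics on $\cE^\pm$ which are constant
in these trivializations near $o$, and for which $\Phi$ is unitary outside a compact
subset of $C$. Let $D^\pm=\sqrt2(\db+\db^*)$, acting on $\cE^\pm$-valued
$(0,\bullet)$-forms.

Near $o$ these operators are direct sums of copies of the lift of $D$, and the rest
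of $M\setminus o$ is compact. The cutoffs near $x$ lift to $C$. So
Lemma \ref{lem:esa} applies to $D^\pm$. A partition of unity and the min-max
principle compare their spectra with those of $\Delta_{\widetilde\Omega}$ and of a
Dirichlet problem on a compact manifold with boundary. Thus $(D^\pm)^2$ satisfy the
trace class hypothesis of Lemma \ref{lem:local}.

\emph{Step 2: the index is holomorphic.}
We claim that the equivariant index of $D^\pm$ is $\chi_\gamma(M,\cE^\pm)$. By
essential self-adjointness and discreteness of the spectrum, $\ker D^\pm$ is the
cohomology of the complex of forms $\alpha$ with $\alpha,\db\alpha\in L^2$. This is
the complex of global sections of a complex of sheaves on $M$. The sheaves are fine,
being modules over the smooth functions that are constant near $o$. It remains to
see that they resolve $\cE^\pm$, which is standard away from $o$.

At $o$ we may take the bundle to be trivial. In degree zero, holomorphic functions
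on a punctured neighbourhood extend by normality, and are square integrable near
$o$ because the volume is finite. In degree $q>0$, multiply by the parallel form
$\sigma^n$ to pass to $(2n,q)$-forms. The point $o$ has a basis of neighbourhoods
whose complements of $o$ are closed submanifolds of punctured Euclidean balls, so
they admit complete K\"ahler metrics. Demailly's theorem
\cite[Th\'eor\`eme 4.1]{Dem} says that on such a manifold, for any K\"ahler form
$i\partial\db\varphi$, every $\db$-closed $(2n,q)$-form in $L^2(e^{-\varphi})$ is
$\db$ of a form in $L^2(e^{-\varphi})$. We take for $\varphi$ the potential of $g$,
which is bounded by \ref{M1}. This proves the claim.

\emph{Step 3: localization.}
Outside a compact subset of $C$, the operators $D^+$ and $\Phi^{-1}D^-\Phi$ have the
same symbol. Add to $D^-$ an odd, symmetric, invariant endomorphism with compact
support in $M\setminus o$, so that they become equal outside a larger compact
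subset. This bounded perturbation preserves the equivariant index and the properties
found in Step 1. By the McKean-Singer formula and \eqref{eq:Epm},
\[
 \chi_\gamma(\mathsf K)
 =\Str(\gamma e^{-\tau(D^+)^2})-\Str(\gamma e^{-\tau(D^-)^2}).
\]
Divide $M\setminus o$ into $\{r<r_1\}$, $\{r_1\le r\le r_2\}$ and the remainder,
with $r_1<r_0$ small and $r_2$ large, and let $\tau\to0$. On the remainder the two
supertraces cancel up to $o(1)$, by Lemma \ref{lem:local}(a). The middle part is
compact and contains no fixed point of $\gamma$, so it contributes $o(1)$ by
Lemma \ref{lem:local}(b). The same holds for the contribution of
$\{r_1\le r<r_0\}$ to $c_\gamma(\tau)$. By Lemma \ref{lem:local}(a), the first part
therefore contributes $\tr(\gamma|\cE_o^\pm)\,c_\gamma(\tau)+o(1)$ to the respective
supertraces. With \eqref{eq:Epm} we obtain
\[
 \chi_\gamma(\mathsf K)=(1-\zeta)^\ell c_\gamma(\tau)+o(1),
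\]
and Lemma \ref{lem:koszul} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RR}]
The upper bound is in \eqref{eq:MS}. For the lower bound, choose the sets $\Omega_x$
to be disjoint. By Lemma \ref{lem:pos} with $\gamma=1$ and $y=1$, the supertrace
densities of $e^{-\tau\Delta_X}$ and $e^{-\tau\Delta_{\widetilde\Omega_x}}$ are
nonnegative. We may therefore discard the complement of the sets $Q_x$ in
\eqref{eq:MS}, and the term $\gamma=1$ in \eqref{eq:images}. With
Lemma \ref{lem:local}(a), this gives
\[
 \chi(X,\OO_X)\ge\sum_x\Str(\mathbf 1_{Q_x}e^{-\tau\Delta_X})
 \ge\sum_x\frac1{|\Gamma_x|}\sum_{\gamma\in\Gamma_x\setminus\{1\}}c_\gamma(\tau)+o(1).
\]
By Proposition \ref{prop:lefschetz}, the right hand side tends to $\sum_x\rho(x)$.
\end{proof}

\section{Proofs of the main results}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequalities in (i) are Proposition \ref{prop:uniform} and
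Theorem \ref{thm:RR}. The count follows because $1-1/|\Gamma_x|\ge1/2$ whenever
$\Gamma_x\ne1$.

For (ii), choose $t\in(0,1)$ with $t^n/(1-t^{k_n})=2^{2n-1}+1$. Then $t$ and
$u=t+t^{-1}-2$ depend only on $n$. All the numbers $\rho(x)$ are nonnegative, so
each of them is at most $2^{2n-1}$ by (i). Proposition \ref{prop:growth} gives
\[
 2^{2n-1}\ge2^{2n-1}+1-\frac1{u^n|\Gamma_x|},
\]
that is, $|\Gamma_x|\le u^{-n}$. We take $N(n)=\lfloor u^{-n}\rfloor$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:index}]
A terminal symplectic variety is smooth in codimension three \cite{Nam}, which
justifies the example. Let $m$ be the Cartier index of $D$ at a singular point $x$.
By faithful flatness it is also the index on the analytic germ. The associated
cyclic cover is thus a connected \'etale cover of degree $m$ of a punctured
neighbourhood of $x$. Hence $m\le|\Gamma_x|\le N(n)$.
\end{proof}

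\begin{remark}
Theorem \ref{thm:main} excludes many non-quotient singularities from projective
symplectic varieties. Let $C$ be the closure of the minimal nilpotent orbit of
$\mathfrak{sl}_{n+1}$, let $m>n$ be prime, and put $\zeta=e^{2\pi i/m}$. Conjugation
by $\operatorname{diag}(1,\zeta,\dots,\zeta^n)$ generates a free symplectic action
of $\Z/m$ on $C\setminus o$. The quotient is a terminal isolated symplectic
singularity. For $m>N(n)$ it occurs on no projective symplectic variety.
\end{remark}

\begin{thebibliography}{BBFJLS}\small
\bibitem[BGD]{BGD} A.~Barns-Graham, N.~Dorey, \emph{A superconformal index for
hyperK\"ahler cones}, arXiv:1812.04565.
\bibitem[BFQ]{BFQ} P.~Baum, W.~Fulton, G.~Quart, \emph{Lefschetz-Riemann-Roch for
singular varieties}, Acta Math. 143 (1979).
\bibitem[Be1]{Bea} A.~Beauville, \emph{Symplectic singularities}, Invent. Math. 139
(2000).
\bibitem[Be2]{BeaList} A.~Beauville, \emph{Holomorphic symplectic geometry: a problem
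list}, arXiv:1002.4321.
\bibitem[BBFJLS]{BBFJLS} G.~Bellamy, C.~Bonnaf\'e, B.~Fu, D.~Juteau, P.~Levy,
E.~Sommers, \emph{A new family of isolated symplectic singularities with trivial local
fundamental group}, Proc. Lond. Math. Soc. 126 (2023).
\bibitem[Bi]{Bir} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties},
Ann. of Math. 190 (2019).
\bibitem[CGH]{CGH} D.~Calderbank, P.~Gauduchon, M.~Herzlich, \emph{Refined Kato
inequalities and conformal weights in Riemannian geometry}, J. Funct. Anal. 173 (2000).
\bibitem[CGT]{CGT} J.~Cheeger, M.~Gromov, M.~Taylor, \emph{Finite propagation speed,
kernel estimates for functions of the Laplace operator, and the geometry of complete
Riemannian manifolds}, J. Differential Geom. 17 (1982).
\bibitem[De]{Dem} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$
d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e
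k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ec. Norm. Sup. 15 (1982).
\bibitem[DT]{DT} B.~Driver, A.~Thalmaier, \emph{Heat equation derivative formulas for
vector bundles}, J. Funct. Anal. 183 (2001).
\bibitem[EFGMS]{EFGMS} P.~Engel, S.~Filipazzi, F.~Greer, M.~Mauri, R.~Svaldi,
\emph{Boundedness of some fibered K-trivial varieties}, preprint (2025).
\bibitem[EGZ]{EGZ} P.~Eyssidieux, V.~Guedj, A.~Zeriahi, \emph{Singular
K\"ahler-Einstein metrics}, J. Amer. Math. Soc. 22 (2009).
\bibitem[FM]{FM} L.~Fu, G.~Menet, \emph{On the Betti numbers of compact holomorphic
symplectic orbifolds of dimension four}, arXiv:2001.06643.
\bibitem[FWWZ]{FWWZ} J.~Fu, B.~Wang, S.~Wang, Z.~Zheng, \emph{A sharp bound for the
second Betti number of hyperk\"ahler sixfolds}, arXiv:2610.15803.
\bibitem[GGK]{GGK} D.~Greb, H.~Guenancia, S.~Kebekus, \emph{Klt varieties with trivial
canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol.
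23 (2019).
\bibitem[GKKP]{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs, T.~Peternell,
\emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES 114 (2011).
\bibitem[Gu]{Guan} D.~Guan, \emph{On the Betti numbers of irreducible compact
hyperk\"ahler manifolds of complex dimension four}, Math. Res. Lett. 8 (2001).
\bibitem[GSS]{GSS} B.~Guo, J.~Song, J.~Sturm, \emph{Ricci entropy, RCD structures and
K\"ahler spaces}, arXiv:2609.28986.
\bibitem[Ji]{Jiang} C.~Jiang, \emph{Positivity of Riemann-Roch polynomials and Todd
classes of hyperk\"ahler manifolds}, J. Algebraic Geom. 32 (2023).
\bibitem[LL]{LL} D.~Li, Y.~Li, \emph{Isolated symplectic singularities admitting
symplectic resolutions}, arXiv:2611.04630.
\bibitem[Na]{Nam} Y.~Namikawa, \emph{A note on symplectic singularities},
arXiv:math/0101028.
\bibitem[NO]{NO} Y.~Namikawa, Y.~Odaka, \emph{Canonical torus action on symplectic
singularities}, arXiv:2503.15791.
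\bibitem[Ni]{Nik} V.~Nikulin, \emph{On Kummer surfaces}, Izv. Akad. Nauk SSSR Ser.
Mat. 39 (1975).
\bibitem[Od]{Od} Y.~Odaka, \emph{Symplectic singularity as hyperK\"ahler cone},
arXiv:2610.35510.
\bibitem[Sz]{Sz} G.~Sz\'ekelyhidi, \emph{Singular K\"ahler-Einstein metrics and RCD
spaces}, arXiv:2408.10747.
\bibitem[XZ]{XZ} C.~Xu, Z.~Zhuang, \emph{Stable degeneration, non-degenerate forms,
and Kaledin's conjecture}, with an appendix by H.~Guenancia, arXiv:2606.02401.
\end{thebibliography}
\end{document}
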